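# The Collatz–Wielandt formula for nonconvex elliptic operators and the sharp Hölder exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arapostathis, Borkar and Kumar proved a two-sided Collatz–Wielandt formula for risk-sensitive control of a reflected diffusion. We extend it, with the same classical test functions, to nonconvex fully nonlinear uniformly elliptic operators with oblique reflection. For continuous coefficients, the two Collatz–Wielandt values are the endpoints of the set of eigenvalues, which is an interval. The values coincide for convex or concave operators, and for all operators that are $C^{1/2}$ in $x$. For every $\gamma<1/2$ we construct a $C^\gamma$ operator for which they differ. The same example shows that the comparison principle, and uniqueness for the Dirichlet problem, can fail for uniformly elliptic equations $F(x,D^2u)=0$ that are Hölder continuous in $x$.

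## 1. Introduction

### 1.1 Setting

Let $Q\subset\mathbb R^n$ be a bounded $C^2$ domain with outer normal $\nu$. Let $\beta\in C^1(\partial Q;\mathbb R^n)$ satisfy $\beta\cdot\nu>0$. For a symmetric matrix $M$, write $|M|$ for its operator norm, and set
$$\mathcal P^+(M)=\Lambda\operatorname{tr}M^+-\lambda\operatorname{tr}M^-,\qquad \mathcal P^-(M)=-\mathcal P^+(-M),\qquad 0<\lambda\le\Lambda .$$
We consider the 1-homogeneous operator
$$\mathcal Gf=f\,F\big(x,\,Df/f,\,D^2f/f\big)$$
on positive functions. We always assume
$$\mathcal P^-(M-M')-L|p-p'|\le F(x,p,M)-F(x,p',M')\le \mathcal P^+(M-M')+L|p-p'|,\tag{F1}$$
$$|F(x,p,M)-F(y,p,M)|\le\omega(|x-y|)(1+|p|+|M|),\tag{F2}$$
where $\omega$ is a modulus of continuity. Sometimes we strengthen (F2) to
$$|F(x,p,M)-F(y,p,M)|\le L|x-y|^\gamma|M|+\omega(|x-y|)(1+|p|).\tag{H$_\gamma$}$$

This class contains the generators of risk-sensitive zero-sum games,
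$$\mathcal Gf=\inf_v\sup_{v'}\Big[\tfrac12\operatorname{tr}\big(a^{vv'}D^2f\big)+b^{vv'}\cdot Df+r^{vv'}f\Big],\tag{1.1}$$
when the coefficients are uniformly bounded and equicontinuous and the $a^{vv'}$ are uniformly positive. Condition (H$_\gamma$) holds if the $a^{vv'}$ are uniformly $C^\gamma$.

An *eigenpair* $(\rho,\varphi)$ consists of $\rho\in\mathbb R$ and a positive viscosity solution $\varphi\in C(\bar Q)$ of
$$\mathcal G\varphi=\rho\varphi\ \text{ in }Q,\qquad \beta\cdot D\varphi=0\ \text{ on }\partial Q.$$
Let $\mathcal C=\{f\in C^2(\bar Q): f>0,\ \beta\cdot Df=0\text{ on }\partial Q\}$, and define
$$\rho_*=\sup_{f\in\mathcal C}\inf_{\pi}\int\frac{\mathcal Gf}{f}\,d\pi,\qquad \rho^*=\inf_{f\in\mathcal C}\sup_{\pi}\int\frac{\mathcal Gf}{f}\,d\pi .$$
Here $\pi$ ranges over probability measures on $\bar Q$, so the inner extrema are the minimum and maximum of $\mathcal Gf/f$.

### 1.2 Known results

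The main theorem of [ABK] concerns (1.1) with a single minimizing player, an uncontrolled $C^{1,\epsilon}$ diffusion matrix, Lipschitz $b$ and $r$, a $C^3$ domain and conormal reflection. It gives a unique normalized eigenpair and the formula $\rho_*=\rho=\rho^*$.

The linear formula is due to Donsker and Varadhan [DV]. Dirichlet versions for Bellman operators are in [QS, Ar]. Versions on $\mathbb R^n$ with uncontrolled diffusion are in [AB, ABBK]; see also the survey [BB]. For nonconvex operators with normal reflection, Patrizi [Pa] proved existence and simplicity of the principal eigenvalue under a structure condition that she verifies for Lipschitz coefficients. Her characterization uses viscosity supersolutions. Passing to classical test functions is not automatic, because solutions of nonconvex equations need not be $C^{1,1}$ [NV].

The formula is tied to the uniqueness problem for viscosity solutions. Ishii and Lions [IL] proved uniqueness for Hölder exponents above $1/2$. Trudinger [Tr], Jensen and Święch [JS], and Krylov [Kr] reached exponents slightly below $1/2$, by an amount depending on the dimension and the ellipticity; see also [CIL, §5.A]. Uniqueness fails for measurable coefficients [Na]. To my knowledge, it was open under (F1)–(F2), and also under (H$_\gamma$) with small $\gamma$.

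### 1.3 New results

**Theorem A.** *Assume* (F1) *and* (F2).

(a) *The set of eigenvalues is exactly the nonempty interval $[\rho_*,\rho^*]$. Every eigenfunction is in $C^{1,\alpha}(\bar Q)$, where $\alpha\in(0,1)$ depends only on $n,\lambda,\Lambda$ and $\min\beta\cdot\nu/|\beta|$.*

(b) *We have $\rho_*=\rho^*$, and the eigenfunction is unique up to a positive factor, in each of the following cases:*

- (i) *$F$ is convex in $M$, or concave in $M$;*
- (ii) (H$_\gamma$) *holds with $\gamma>\frac{1-\alpha}{2-\alpha}$. In particular, $\gamma=\frac12$ always suffices.*

Theorem A contains the main theorem of [ABK]. In their setting, linear Schauder theory upgrades $\varphi$ from $C^{1,\alpha}$ to $C^2(\bar Q)$.

**Theorem B.** *For every $\gamma\in(0,\frac12)$ there are a dimension $n$, a ball $Q\subset\mathbb R^n$ and a uniformly elliptic operator $F_1(x,M)$ with*
$$|F_1(x,M)-F_1(y,M)|\le C|x-y|^\gamma(1+|M|)\tag{1.2}$$
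*such that the following hold.*

(a) *There are $u,v\in C^1(\bar Q)$ with $F_1(x,D^2u)=0$ and $F_1(x,D^2v)\ge1$ in the viscosity sense, and $\max_{\bar Q}(v-u)>\max_{\partial Q}(v-u)$.*

(b) *The problem $F_1(x,D^2U)=0$ in $Q$, $U=0$ on $\partial Q$, has at least two viscosity solutions in $C(\bar Q)$.*

(c) *For $\beta=\nu$ and $F(x,p,M)=\delta F_1(x,M/\delta)$ with $\delta>0$ small, we have $\rho_*<\rho^*$. Hence a continuum of eigenvalues have positive eigenfunctions.*

Thus $1/2$ is exactly the least exponent for which the Collatz–Wielandt formula holds in all dimensions and for all ellipticity constants.

The operator $F_1$ is not constructed to be homogeneous in $M$, so writing it in the form (1.1) allows unbounded running costs. I do not claim sharpness within the subclass of bounded costs.

## 2. Proof of Theorem A

### 2.1 Standard tools

Fix $d\in C^2(\mathbb R^n)$, positive in $Q$ and equal to the signed distance near $\partial Q$. For our equations the strong and relaxed viscosity boundary conditions are equivalent, and solutions are stable under uniform limits (see [LZ, §§2–3] and [CIL, §7]). We use the strong maximum principle, Hopf's lemma and the following four facts.

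**(T1)** [LZ, Theorem 1.1]. Suppose $u$ is continuous, $|u|\le K$, $\mathcal P^-(D^2u)\le K(1+|Du|)$ and $\mathcal P^+(D^2u)\ge-K(1+|Du|)$. Suppose also that $\beta\cdot Du=g$ on the boundary, with $g$ continuous and $|g|\le K$. Then $u$ satisfies a uniform local Hölder estimate up to the boundary, independent of the modulus of continuity of $\beta$.

The statement in [LZ] has no lower-order terms. They are removed by passing to $(u(x)+K+1)e^t\cos\tau$ for $|t|,|\tau|<1$. This function lies in a homogeneous Pucci class in $n+2$ variables, since $a:D^2+b\cdot D+c$ lifts to $a:D_x^2+b\cdot D_x\partial_t+(C+c)\partial_t^2+C\partial_\tau^2$.

**(T2)** [CC, Corollary 5.7], [LZ, Theorem 1.2]. Solutions of a uniformly elliptic equation $F(D^2u)=0$ satisfy $C^{1,\alpha_0}$ estimates in the interior, and up to a flat boundary carrying a constant oblique condition. We fix $\alpha=\alpha_0/2$. By scaling, if $F(0)=0$, such a solution on $\mathbb R^n$ or a half-space with growth $O(|x|^{1+\alpha})$ is affine.

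**(T3)** [DI, Is]. Let $\beta$ be smooth. Let $E(x,r,p,M)$ be elliptic and Lipschitz in $(r,p,M)$, with $E+r$ nonincreasing in $r$. Suppose $E$ is continuous in $x$, uniformly in $(p,M)$ and in bounded $r$. Then comparison holds for $E=0$, $\beta\cdot Du=0$, and Perron's method gives a unique continuous solution.

**(T4)** [CC, Chapters 7–8], [Sw]. If $F(x,M)$ satisfies (F1)–(F2) and is convex or concave in $M$, then viscosity solutions of $F(x,D^2u)=0$ are in $W^{2,q}_{\rm loc}$ for all $q<\infty$. Also, for smooth $h$, the solution of $\mathcal P^+(D^2\zeta)=-h$ in a ball with zero boundary values is $C^2$ inside. Its $C^1$ norm on compact subsets is at most $C\|h\|_{L^{2n}}$.

### 2.2 Regularity

The next lemma is Caffarelli's perturbation method in its usual blow-up form. Closely related estimates are in [BSR].

**Lemma 1.** *Every eigenfunction $\varphi$ is in $C^{1,\alpha}(\bar Q)$. In particular, $\beta\cdot D\varphi=0$ holds classically.*

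*Proof.* The function $\varphi$ solves $\tilde F(x,D\varphi,D^2\varphi)=0$, where
$$\tilde F(x,p,M)=\varphi(x)\big[F(x,p/\varphi(x),M/\varphi(x))-\rho\big].$$
This operator satisfies (F1)–(F2) with another modulus. Let $E(x,r)$ be the uniform distance from $\varphi$ to the affine functions on $Q\cap B_r(x)$, and put
$$\theta(r)=\sup\{t^{-1-\alpha}E(x,t):x\in\bar Q,\ t\ge r\}.$$
By Campanato's criterion it suffices to show that $\theta$ is bounded.

If it is not, there are $x_j$ and $r_j\to0$ with $\theta_j=\theta(r_j)\to\infty$ and $E(x_j,r_j)\ge\frac12\theta_jr_j^{1+\alpha}$. Let $l_j$ be a best affine approximation on $Q\cap B_{r_j}(x_j)$, and set
$$\varphi_j(y)=\frac{(\varphi-l_j)(x_j+r_jy)}{\theta_jr_j^{1+\alpha}}.$$
Comparing best approximations at dyadic radii gives $|Dl_j|\le C\theta_j$ and $|\varphi_j(y)|\le C(1+|y|)^{1+\alpha}$. With $t_j=\theta_jr_j^{\alpha-1}$, the function $\varphi_j$ solves
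$$t_j^{-1}\tilde F\big(x_j+r_jy,\ Dl_j+t_jr_jD\varphi_j,\ t_jD^2\varphi_j\big)=0.$$
Along a subsequence, these operators converge locally uniformly to a uniformly elliptic $F_\infty(M)$ with $F_\infty(0)=0$. The rescaled domains converge to $\mathbb R^n$ or to a half-space.

In the half-space case, the boundary condition is locally $\beta\cdot D\varphi_j=c_j+O(r_j^{1-\alpha})$ for some constants $c_j$. These constants are bounded. Indeed, let $d_j$ be the rescaled distance and $y_j$ a boundary point nearest to $0$. For fixed large $k$ and $K$, the function $K(|y-y_j|^2+1-e^{-kd_j})$ is a strict supersolution on $\{|y-y_j|<1,\ 0<d_j<1/k\}$. A vertical translate of it touches $\varphi_j$ from above at a point with $d_j=0$. This bounds $c_j$ on one side, and the negative barrier bounds it on the other.

By (T1), a subsequence of $\varphi_j$ converges locally uniformly. By (T2), the limit is affine. This contradicts the lower bound on $E(x_j,r_j)$. ∎

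### 2.3 Classical approximation without convexity

Put $H(x,p,M)=F(x,p,M+p\otimes p)$ and $H[U]=H(x,DU,D^2U)$. Then $\mathcal G(e^U)/e^U=H[U]$. For $p$ in bounded sets, $H$ has the same structure as $F$.

**Lemma 2.** *Assume* (H$_\gamma$) *with $\gamma>\frac{1-\alpha}{2-\alpha}$. Let $u\in C^{1,\alpha}(\bar Q)$ satisfy $H[u]\le\rho$ in the viscosity sense in $Q$, and $\beta\cdot Du=0$ on $\partial Q$. Then there are $U_j\in C^2(\bar Q)$ with*
$$U_j\to u\text{ in }C^1(\bar Q),\qquad \beta\cdot DU_j=0\text{ on }\partial Q,\qquad H[U_j]\le\rho+o(1)\text{ on }\bar Q.$$
*The symmetric statement holds if $H[u]\ge\rho$.*

*Proof.* The symmetric statement follows by the same proof, applied to $-u$ and $-H(x,-p,-M)$.

*Step 1: a semiconcave approximation.* We first subtract a mollification, as in [CIL, §5.A] and [Kr]. Extend $u$ to $C^{1,\alpha}_c(\mathbb R^n)$, let $g$ be its mollification at scale $t$, and set $z=u-g$. Then
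$$|z|+|Dz|\le\delta:=Ct^\alpha,\qquad |D^2g|\le Ct^{\alpha-1},\qquad |D^3g|\le Ct^{\alpha-2}.$$
Take $\varepsilon=t^{2-2\alpha+\iota}$ with $\iota>0$ small. Since $\gamma(2-\alpha)>1-\alpha$,
$$\frac{(\delta\varepsilon)^{2\gamma}}{\varepsilon}+\big((\delta\varepsilon)^\gamma+\varepsilon\big)\|D^2g\|_\infty+\delta\varepsilon\|D^3g\|_\infty\to0\quad\text{as }t\to0.\tag{2.1}$$

Let $z_\varepsilon(x)=\min_y\{z(y)+|x-y|^2/2\varepsilon\}$. This function is $\delta$-Lipschitz and semiconcave. At almost every $x$ it has a second-order expansion, with gradient $q$ and Hessian $X\le I/\varepsilon$. The minimizer $y$ then satisfies $x-y=\varepsilon q$, so $|x-y|\le\delta\varepsilon$.

Let $J$ be a symmetric orthogonal matrix commuting with $X$ such that $JX\ge0$. Put $\sigma=L(\delta\varepsilon)^\gamma/\lambda$, which is at most $1$ for small $t$. Use
$$z(y+k)\ge z_\varepsilon(x+h)-|x+h-y-k|^2/2\varepsilon\qquad\text{with } h=(I+\sigma J)k.$$
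Since $(I+\sigma J)X(I+\sigma J)\ge X+\sigma JX$, the pair $(q,\ X+\sigma JX-\sigma^2I/\varepsilon)$ is a subjet of $z$ at $y$. If $\operatorname{dist}(x,\partial Q)>\delta\varepsilon$, then $y\in Q$, and therefore
$$H\big(y,Dg(y)+q,D^2g(y)+X\big)\le\rho-\lambda\sigma|X|+n\Lambda\sigma^2/\varepsilon .$$
By (H$_\gamma$) and (2.1), replacing $y$ by $x$ costs at most $\lambda\sigma|X|+o(1)$. Thus $H[g+z_\varepsilon]\le\rho+o(1)$ almost everywhere outside the boundary layer of width $\delta\varepsilon$.

*Step 2: the boundary layer.* Inside the layer, $H[g+z_\varepsilon]\le2n\Lambda/\varepsilon$ almost everywhere, for small $t$. Let $\psi=-K\delta^2\varepsilon e^{-d/(\delta\varepsilon)}$ with $K=9n\Lambda/\lambda$. Near $\bar Q$ we have $|\psi|+|D\psi|\le C\delta$ and
$$\mathcal P^+(D^2\psi)\le-\lambda K\varepsilon^{-1}e^{-d/(\delta\varepsilon)}|Dd|^2+C\delta .$$
So $V=g+z_\varepsilon+\psi$ satisfies $H[V]\le\rho+o(1)$ almost everywhere in $Q$. Given $\eta>0$, fix $t$ so that $H[V]\le\rho+\eta$ a.e. in $Q$, and $|V-u|+|DV-Du|\le\eta$ a.e. in a neighbourhood of $\bar Q$.

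*Step 3: smoothing.* Let $V_\tau$ be mollifications of $V$. By semiconcavity, $D^2V_\tau$ is bounded above uniformly in $\tau$. Moreover, $(DV_\tau,D^2V_\tau)$ converges almost everywhere to the pointwise derivatives of $V$. By dominated convergence, $(H[V_\tau]-\rho-\eta)^+\to0$ in $L^{2n}(Q)$.

Majorize these continuous functions on $\bar Q$ by $h_\tau\in C_c^\infty(\mathbb R^n)$ with $\|h_\tau\|_{L^{2n}}\to0$. By (T4), on a ball containing $\bar Q$ there are solutions of $\mathcal P^+(D^2\zeta_\tau)=-h_\tau$ with $\zeta_\tau\to0$ in $C^1(\bar Q)$. For small $\tau$, the function $W=V_\tau+\zeta_\tau\in C^2(\bar Q)$ satisfies $H[W]\le\rho+2\eta$ and $\|W-u\|_{C^1}\le C\eta$.

*Step 4: the boundary condition.* Subtract $C\eta d$ from $W$ so that $m=\beta\cdot DW/(\beta\cdot\nu)$ satisfies $0<m\le C\eta$ on $\partial Q$. This changes $H[W]$ by $O(\eta)$.

Choose $h\in C^2(\bar Q)$, positive in $Q$, with $h=0$ and $Dh=-m\nu$ on $\partial Q$. For example, extend $m$ to a positive $C^1$ function and take $h(x)=d(x)\int m(x-d(x)y)\,\vartheta(y)\,dy$, where $\vartheta$ is a mollifier. One integration by parts shows that $Dh$ is $C^1$.

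Then $U=W-\epsilon e^{-h/\epsilon}$ satisfies $\beta\cdot DU=0$ on $\partial Q$, and
$$H[U]\le H[W]+e^{-h/\epsilon}\big(C_h-\lambda|Dh|^2/\epsilon\big).$$
Since $Dh\ne0$ on $\partial Q$, for small $\epsilon$ we get $H[U]\le\rho+C\eta$ and $\|U-u\|_{C^1}\le C\eta$. ∎

### 2.4 Completion of the proof

*Step 1: every eigenvalue lies in $[\rho_*,\rho^*]$.* Let $(\rho,e^u)$ be an eigenpair and let $e^U\in\mathcal C$. The function $u-U+\epsilon d$ has negative $\beta$-derivative on $\partial Q$, so its maximum is interior. At that point $H[U-\epsilon d]\ge\rho$. Letting $\epsilon\to0$ gives $\max H[U]\ge\rho$. Hence $\rho^*\ge\rho$, and symmetrically $\rho_*\le\rho$.

*Step 2: case (ii), given an eigenpair.* Lemmas 1 and 2 give $\rho^*\le\rho\le\rho_*$, so all three are equal.

Let $e^{u_1},e^{u_2}$ be eigenfunctions, and approximate $u_2$ by $U_j$ as in Lemma 2. Since $U_j$ is $C^2$, the function $z=u_1-U_j$ is a viscosity solution of $\mathcal P^+(D^2z)+C|Dz|\ge-o(1)$. In the limit,
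$$\mathcal P^+\big(D^2(u_1-u_2)\big)+C|D(u_1-u_2)|\ge0\ \text{ in }Q,\qquad\beta\cdot D(u_1-u_2)=0\ \text{ on }\partial Q.\tag{2.2}$$
By the strong maximum principle and Hopf's lemma, $u_1-u_2$ is constant.

*Step 3: truncated operators.* In the spirit of [CKLS, Kr], define
$$F_K^+(x,p,M)=\min_{|p'|,|M'|\le K}\big[F(x,p',M')+\mathcal P^+(M-M')+L|p-p'|\big],$$
$$F_K^-(x,p,M)=\max_{|p'|,|M'|\le K}\big[F(x,p',M')+\mathcal P^-(M-M')-L|p-p'|\big].$$
Then $F_K^-\le F\le F_K^+$, with equality when $|p|,|M|\le K$. For $t\in[0,1]$, the operator $F_{K,t}=tF_K^++(1-t)F_K^-$ satisfies (F1). It is continuous in $x$ uniformly in $(p,M)$, so it satisfies (H$_1$).

Its homogeneous version $G(x,f,p,M)=fF_{K,t}(x,p/f,M/f)$ is built from the expressions
$$fF(x,p',M')+\mathcal P^\pm(M-fM')\pm L|p-fp'|.$$
It therefore extends to all real $f$ and is Lipschitz in $(f,p,M)$. With $C_0=\max|F(\cdot,0,0)|$, for $f\ge0$ we have
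$$\mathcal P^-(M)-L|p|-C_0f\le G(x,f,p,M)\le\mathcal P^+(M)+L|p|+C_0f.\tag{2.3}$$

We show that $F_{K,t}$ has an eigenpair. Choose smooth fields $\beta_j\to\beta$ uniformly, and a large constant $B$. For continuous $g$ with $0\le g\le1$, let $R_jg$ be the solution, given by (T3), of
$$Bf-G[f]=g+1/j,\qquad\beta_j\cdot Df=0.$$
Comparison with constants gives
$$\frac{\min g+1/j}{B+C_0}\le R_jg\le\frac{2}{B-C_0}.$$
The map $R_j$ is continuous by comparison and compact by (T1). Schauder's theorem gives a fixed point $g_j=m_jR_jg_j$, where $m_j=1/\max R_jg_j$. The lower bound forces $0<m_j\le B+C_0$. By homogeneity,
$$G[g_j]=(B-m_j)g_j-m_j/j,\qquad\max g_j=1.$$
By (T1) we may pass to a limit along a subsequence. The limit function is positive by (2.3), the strong maximum principle and Hopf's lemma. It is therefore an eigenfunction.

*Step 4: proof of (a).* By Step 2, $F_{K,t}$ has a unique eigenvalue $\rho_{K,t}$, equal to both of its Collatz–Wielandt values. It is thus both an infimum and a supremum of continuous functions of $t$, and so is continuous in $t$. Testing with $f=1$ gives $|\rho_{K,t}|\le C_0$.

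The bounds (2.3) do not depend on $K$. Hence, as $K\to\infty$, normalized eigenpairs of $F_{K,t_K}$ subconverge for any choice of $t_K$. The limit function is positive as before, so the limit is an eigenpair of $F$. In particular, $\rho_*\le\rho^*$ by Step 1.

Since $F_K^-\le F\le F_K^+$, we have $\rho_{K,0}\le\rho_*\le\rho^*\le\rho_{K,1}$. Given $\rho\in[\rho_*,\rho^*]$, choose $t_K$ with $\rho_{K,t_K}=\rho$. The limit is an eigenpair with eigenvalue $\rho$. This proves (a), and with Step 2 it proves (b)(ii).

*Step 5: case (i).* Let $(\rho_i,e^{u_i})$, $i=1,2$, be eigenpairs with $\rho_1\ge\rho_2$. Apply (T4) to $(x,M)\mapsto H(x,Du_i(x),M)-\rho_i$. This gives $u_i\in W^{2,q}_{\rm loc}$ for all finite $q$, so the equations hold almost everywhere. Subtracting them gives (2.2). Thus $u_1-u_2$ is constant and $\rho_1=\rho_2$. By (a), $\rho_*=\rho^*$. ∎

## 3. Proof of Theorem B

We construct a solution $u$ of a translation-invariant equation whose Hessian blows up rapidly at a Cantor set $\Sigma$. We then add a milder function $w$ that has a convex direction almost everywhere off $\Sigma$, and yet has an interior maximum. The oscillations of $u$ prevent test functions from touching $u+w$ on $\Sigma$.

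Building an equation from a function whose Hessian differences are uniformly indefinite is the method of Nadirashvili and Vlăduţ [NV]. Chu [Ch] used a harmonic cubic background to localize their singularities, obtaining $C^{1,1}$ solutions with large singular sets. Here we iterate smooth anisotropic perturbations of cubics. At each stage, indefiniteness is supplied by one block of variables in which the perturbation varies slowly, and this role rotates among the blocks.

### 3.1 Polynomials, boxes and parameters

Choose an integer $N\ge6$ with $\gamma<\frac{N-4}{2N-6}$. Put $m=4N^2$ and $n=Nm$. Split $\mathbb R^n$ into coordinate blocks $E_k$ of dimension $m$, indexed by $k$ modulo $N$. Write $D_k^2$ for the Hessian restricted to $E_k$.

**Polynomials.** On $E_k\cong\mathbb C^{m/2}$ let $h(z)=\sum_j\operatorname{Re}z_j^3$. The linear map $z\mapsto D^2h(z)$ is injective and has traceless values. The traceless symmetric matrices on $E_k$ form a space of dimension $m(m+1)/2-1\ge1+n+nN$. We can therefore choose an injective linear map into this space,
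$$(t,z,\xi)\in\mathbb R\times\mathbb R^n\times(\mathbb R^n)^N\ \longmapsto\ tZ+X(z)+Y(\xi),$$
with $X(z)=D^2h(z)$ for $z\in E_k$. We suppress its dependence on $k$ modulo $N$. Since its values are traceless, there is $c_0>0$ such that
$$\lambda_{\max}\big(tZ+X(z)+Y(\xi)\big)\ge c_0(|t|+|z|+|\xi|)\quad\text{for all }(t,z,\xi).\tag{3.1}$$

For $z=z'+z''\in E_k\oplus E_k^\perp$, put
$$P_k(z;\xi)=h(z')+\tfrac12z'\cdot\big(Z+X(z'')+Y(\xi)\big)z'.$$
Then
$$D_k^2P_k=Z+X(z)+Y(\xi),\qquad D_j^2P_k=0\quad\text{if }j\not\equiv k\pmod N.\tag{3.2}$$

**Boxes.** Let $1/s$ be a large even integer. Let $S_k$ be the diagonal matrix equal to $\frac12$ on $E_{k-1}\oplus E_k$ and to $s$ on the other blocks. Set $R_0=I$ and $R_{k+1}=R_kS_k$.

Tile $[-1,1]^n$ by the grid of boxes $\zeta+S_k[-2,2]^n$, and let $\mathcal D_k$ be the set of centres $\zeta$, called *digits*. Distinct digits are at least $4s$ apart. A *box of generation $k$* is a set
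$$x_B+R_k[-1,1]^n,\qquad x_B=\sum_{i=0}^{k-1}R_i\zeta_i,\quad\zeta_i\in\mathcal D_i .$$
Its *double* is $x_B+R_k[-2,2]^n$. The doubles of generation $k+1$ tile the boxes of generation $k$. For $x$ in the interior of a double of generation $k$, put
$$z_k(x)=R_k^{-1}(x-x_B),\qquad\xi_k(x)=(\zeta_{k-1},\dots,\zeta_{k-N}),$$
with $\zeta_i=0$ for $i<0$.

Let $K_k$ be the union of the boxes of generation $k$, let $K_{-1}=\mathbb R^n$, and let $\Sigma=\bigcap_kK_k$. Points of $K_k\setminus K_{k+1}$ are said to have *depth $k$*.

**Parameters.** We first fix a small $\kappa>0$, as specified in Lemma 3, and then take $s$ sufficiently small. Put
$$A=\kappa s,\qquad\ell=(s^{N-2}/4)^{1/N},\qquad\mu=A/\ell^2,\qquad\Theta=\mu^N=16\kappa^Ns^{4-N}.$$
Then $R_{k+N}=\ell^NR_k$, and $s\Theta\to\infty$ as $s\to0$. For small $s$,
$$\mu\ge6,\qquad\mu\ell<1,\qquad\ell^\gamma\mu^{1-\gamma}\ge3.\tag{3.3}$$
The last inequality holds because $\gamma(N-2)<(1-\gamma)(N-4)$.

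Constants $c,C$ are independent of $\kappa$, $s$ and the generation. Constants $c_*,C_*$ may depend on $\kappa$ and $s$, but not on the generation. The notation $o(1)$ refers to $s\to0$, uniformly in the generation.

### 3.2 The singular solution

Fix $\chi\in C_c^\infty((-2,2)^n)$ with $\chi=1$ on $[-1,1]^n$. Define
$$u_k=A^k\chi(z_k)P_k(z_k;\xi_k)$$
on the doubles of generation $k$, and $u_k=0$ elsewhere. Let $u=\sum_{k\ge0}u_k$. We have
$$|u_k|\le CA^k,\qquad|Du_k|\le C_*(\mu\ell)^k,\qquad|D^2u_k|\le C_*\mu^k,\qquad|D^3u_k|\le C_*(\mu/\ell)^k.\tag{3.4}$$
So $u\in C^1_c(\mathbb R^n)$. Near a point of depth $k$ we have $u=u_0+\dots+u_{k+1}$, so $u$ is smooth off $\Sigma$.

Let $R_i|_{E_k}$ denote the scalar by which $R_i$ acts on $E_k$. Put $a_k=A^k(R_k|_{E_k})^{-2}$. Then $c_*\mu^k\le a_k\le C_*\mu^k$ and $a_{k+N}=\Theta a_k$. By (3.2), on $K_k$,
$$a_k^{-1}D_k^2(u_0+\dots+u_k)=\sum_{0\le r\le k/N}\Theta^{-r}\big[Z+X(z_{k-rN})+Y(\xi_{k-rN})\big].\tag{3.5}$$
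The next term satisfies $a_k^{-1}|D_k^2u_{k+1}|\le CA$. Hence, at depth $k\ge0$,
$$a_k^{-1}D_k^2u=Z+X(z_k)+Y(\xi_k)+o(1),\qquad c_*\mu^k\le|D^2u|\le C_*\mu^k.\tag{3.6}$$

**Lemma 3.** *For all $x,y\in K_0\setminus\Sigma$,*
$$\lambda_{\max}\big(D^2u(x)-D^2u(y)\big)\ge c_*\,|D^2u(x)-D^2u(y)|.$$

*Proof.* **Case 1: the depths differ by at least two.** Let $k$ be the larger depth. At the shallower point only $u_0,\dots,u_{k-1}$ contribute. We have $|D_k^2u_i|\le Cb_i$, where $b_i=A^i(R_i|_{E_k})^{-2}$.

The matrix $S_i$ equals $s$ on $E_k$ unless $i\equiv k$ or $i\equiv k+1$. So, for nonnegative indices,
$$\frac{b_{k-j}}{a_k}=\Big(\frac s\kappa\Big)^j\quad(1\le j\le N-2),\qquad\frac{b_{k-N+1}}{a_k}=\frac{4A}{\Theta},\qquad b_{i-N}=\frac{b_i}{\Theta}.$$
Thus $\sum_{i<k}b_i=o(1)\,a_k$. By (3.6) and (3.1), the Hessian difference restricted to $E_k$ has an eigenvalue at least $c_0a_k/2$ and an eigenvalue at most $-c_0a_k/2$. The full difference has norm at most $C_*\mu^k$. This proves the claim in Case 1.

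**Case 2: both depths lie in $\{k,k+1\}$, with $k\ge0$.** Put $\tau=|z_k(x)-z_k(y)|$. If $x$ and $y$ lie in different boxes of generation $k$, let $q\ge0$ be the least integer with $\xi_{k-qN}(x)\ne\xi_{k-qN}(y)$, and set
$$\bar\xi=\Theta^{-q}\big(\xi_{k-qN}(x)-\xi_{k-qN}(y)\big),\qquad\sigma=|\bar\xi|\ge4s\Theta^{-q}.$$
If they lie in the same box, set $q=\infty$, $\bar\xi=0$ and $\sigma=0$. In both situations the digits $\zeta_i$ of $x$ and $y$ agree for $k-qN\le i<k$.

*Lower bound on $E_k$.* Since $z_i=\zeta_i+S_iz_{i+1}$, we have $|z_{k-rN}(x)-z_{k-rN}(y)|\le\tau$ for $r\le q$. The terms of (3.5) with $r>q$ sum to $O(\Theta^{-q-1})$. The difference of (3.5) between $x$ and $y$ is therefore
$$X\big(z_k(x)-z_k(y)\big)+Y(\bar\xi)+O\Big(\frac\tau\Theta+\frac{\sigma}{s\Theta}\Big).$$

It remains to include $u_{k+1}$ and $u_{k+2}$. For $j=1,2$, the restriction of $A^{-k}u_{k+j}$ to a box of generation $k$ is a smooth function of $(z_k,\xi_k)\in[-1,1]^{n+nN}$. This function is the same for all such boxes, and is a sum of disjointly supported bumps of amplitude $(\kappa s)^j$.

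Both $S_k$ and $S_{k+1}$ equal $\frac12$ on $E_k$. So two derivatives in $E_k$ cost only a factor $C4^j$. One further derivative, in any component of $(z_k,\xi_k)$, costs at most $Cs^{-j}$. Hence $a_k^{-1}D_k^2(u_{k+1}+u_{k+2})$ is a $C\kappa$-Lipschitz function of $(z_k,\xi_k)$.

Also $|\xi_k(x)-\xi_k(y)|\le\sigma$, because the left side equals $\sigma$ if $q=0$ and vanishes otherwise. We now fix $\kappa$ so that $C\kappa\le c_0/4$. For small $s$, (3.1) gives
$$\lambda_{\max}\big(D^2u(x)-D^2u(y)\big)\ge\tfrac12c_0a_k(\tau+\sigma).\tag{3.7}$$

*Upper bound on the full difference.* Only the terms $u_i$ with $i\le k+2$ occur. By (3.4), those with $i\le k-qN+N$ contribute at most $C_*\mu^k\Theta^{-q}\le C_*\mu^k\sigma$ in total.

For each remaining $i$, the restriction of $u_i$ to a box of generation $k$ depends only on $z_k$ and on digits shared by $x$ and $y$. Its restrictions to the two boxes are thus translates of each other. By (3.4), it contributes at most $C_*(\mu/\ell)^i\ell^k\tau$. Summing over $i$,
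$$|D^2u(x)-D^2u(y)|\le C_*\mu^k(\tau+\sigma).$$
Together with (3.7), this proves the lemma. ∎

### 3.3 The perturbation

Let $Q$ be the ball centred at $0$ of radius $R=3^{N+1}n^2$. The function $u$ vanishes near $\partial Q$. The next construction is a variant of the usual laminate constructions.

**Lemma 4.** *There is $w\in C^1(\bar Q)\cap C^{1,1}_{\rm loc}(Q\setminus\Sigma)$ with the following properties.*

1. *$\nu\cdot Dw<0$ on $\partial Q$.*
2. *At almost every point of $Q$ of depth $k\ge-1$, we have $\lambda_{\max}(D^2w)\ge c3^k$ and $|D^2w|\le C_*3^k$.*
3. *No $C^2$ function touches $u$ or $u+w$, from either side, at a point of $\Sigma$.*

*Proof.* Write $K_k=\prod_{i=1}^nK_k^i$. The set $K_k^i$ is a union of intervals of half-length $r_{i,k}$, the $i$-th diagonal entry of $R_k$. Let $\eta\in C^{1,1}(\mathbb R)$ be supported in $[-2,2]$, with $\eta''=-1$ for $|t|<1$ and $\eta''=1$ for $1<|t|<2$. For $k\ge1$ put
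$$f_{i,k}(t)=3^kr_{i,k}^2\sum_{t_0}\eta\Big(\frac{t-t_0}{r_{i,k}}\Big),$$
where $t_0$ runs over the centres of the intervals of $K_k^i$. This function is supported in $K^i_{k-1}$. Almost everywhere, its second derivative is $-3^k$ on $K_k^i$ and $3^k$ on $K_{k-1}^i\setminus K_k^i$. Let $f_{i,0}$ be an even $C^{1,1}$ function with second derivative $-1$ for $|t|<1$ and $1/(2R)$ for $|t|>1$.

For $k\ge0$ let $\chi_k=\chi(z_k)$ on the doubles of generation $k$, and $\chi_k=0$ elsewhere. For $k<0$ let $\chi_k=1$. Define
$$w=\sum_{k\ge0}w_k,\qquad w_k(x)=\chi_{k-N}(x)\sum_{i=1}^nf_{i,k}(x_i).$$
On $Q$,
$$|D^jw_k|\le C_*3^k\ell^{(2-j)k},\qquad j=0,1,2.\tag{3.8}$$
Since $3\ell<1$, we have $w\in C^1(\bar Q)$. The sum is locally finite off $\Sigma$.

(1) Near $\partial Q$ only the terms with $k<N$ are present. We have $tf_{i,0}'(t)\le0$ on $[-R,R]$, and $tf'_{i,0}(t)\le-|t|/2$ for $1\le|t|\le R$. For $k\ge1$ we have $|tf'_{i,k}(t)|\le3^k$. Hence $x\cdot Dw\le-R/(2\sqrt n)+n3^N<0$ on $\partial Q$.

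(2) On the set of points of depth $k$,
$$w=\sum_{j\le k+N}\sum_lf_{l,j}(x_l)+\chi_{k+1}\sum_lf_{l,k+N+1}(x_l).$$
The upper bound follows from (3.8). For the lower bound, choose $i$ with $x_i\notin K^i_{k+1}$. Then $f_{i,j}$ vanishes near $x_i$ for $j\ge k+2$. So $\partial_{ii}$ of the first sum equals $1/(2R)$ if $k=-1$. If $k\ge0$, it equals
$$3^{k+1}-\sum_{j=0}^k3^j\ge3^{k+1}/2.$$
Any two diagonal entries of $R_{k+1}$ have ratio at most $(2s)^{-2}$. Therefore $r_{l,k+N+1}/r_{i,k+1}\le s^{N-4}$ for all $l$, and $\partial_{ii}$ of the second term is $O(3^ks^{2(N-4)})$. This is negligible for small $s$.

(3) Let $x\in\Sigma$ and $k\ge0$. By (3.1), the matrix $Z+X(z_k(x))+Y(\xi_k(x))$ has unit eigenvectors $e_+,e_-\in E_k$ with eigenvalues at least $c_0$ and at most $-c_0$, respectively. Put $y_\pm=R_ke_\pm/2$.

The $E_k$-component of $z_k(x)$ lies in $[-\frac12,\frac12]^m$. So $x+y_\pm$ and $x-y_\pm$ lie in the generation-$k$ box of $x$. On this box $u_0+\dots+u_k$ is a cubic polynomial, whose second differences are given exactly by (3.5). The rest of $u$ is $O(A^{k+1})$. Thus, for small $s$,
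$$\pm\big[u(x+y_\pm)+u(x-y_\pm)-2u(x)\big]\ge c_0A^k/8.$$
By (3.8), the corresponding second differences of $w$ have size at most $C_*3^k\ell^{2k}=C_*(3/\mu)^kA^k$. Finally, $A^k/|y_\pm|^2=4a_k\to\infty$. So the second difference quotients of $u$ and of $u+w$ at $x$ are unbounded above and below. ∎

### 3.4 The operator

Put $\mathcal P_0(M)=\operatorname{tr}M^+-\Lambda_0\operatorname{tr}M^-$. By Lemma 3, for large $\Lambda_0$ we have $\mathcal P_0(D^2u(x)-D^2u(y))\le0$ for all $x,y\in K_0\setminus\Sigma$. Hence
$$F_0(M)=\sup_{y\in K_0\setminus\Sigma}\mathcal P_0\big(M-D^2u(y)\big)$$
is finite and uniformly elliptic, and $F_0(D^2u)=0$ on $K_0\setminus\Sigma$. Put $g=F_0(D^2u)$ off $\Sigma$ and $g=0$ on $\Sigma$. This function is bounded and Lipschitz, because it vanishes on $K_0$ and $u=u_0$ outside $K_0$ and near $\partial K_0$.

Let $v=u+w$. Let $\Omega\subset Q\setminus\Sigma$ be the full-measure set on which $w$ is twice differentiable and Lemma 4(2) holds. Take $\lambda=\frac12$. By Lemma 4(2), we can take $\Lambda\ge\Lambda_0+1$ so large that
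$$\mathcal P^-(-D^2w(y))\le-2\quad\text{for all }y\in\Omega.\tag{3.9}$$
For $y\in\Omega$ of depth $k$, define
$$T_y(x,M)=1+\mathcal P^-\big(M-D^2v(y)\big)-B\mu^k|x-y|^\gamma,$$
where $B$ is a large constant chosen below. Set
$$F_1(x,M)=\max\Big\{F_0(M)-g(x),\ \sup_{y\in\Omega}T_y(x,M)\Big\}.$$

We have $\mathcal P^-(M)\le\mathcal P_0(M)-\frac12|M|$ and $\mathcal P_0(M-D^2u(y))\le F_0(M)-g(y)$. With Lemma 4(2), this gives
$$T_y(x,M)\le F_0(M)-g(x)+C_*3^k-\tfrac12|M-D^2u(y)|-B\mu^k|x-y|^\gamma,\tag{3.10}$$
where $C_*$ does not depend on $B$.

**Ellipticity and Hölder continuity.** By (3.6), (3.10) and $\mu\ge6$, the supremum may be restricted to those $y$ for which $\mu^k\le C_*(1+|M|)$. This restriction does not depend on $x$. Hence $F_1$ is finite and satisfies (1.2). It is uniformly elliptic, being a supremum of $(\lambda,\Lambda)$-elliptic operators.

**The function $v$ is a strict subsolution.** Taking $y=x$ gives $F_1(x,D^2v(x))\ge1$ for $x\in\Omega$. Since $v$ is locally $C^{1,1}$ off $\Sigma$, Jensen's lemma [CIL, Lemma A.3] gives the same inequality in the viscosity sense on $Q\setminus\Sigma$. By Lemma 4(3), there is nothing to check on $\Sigma$.

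**The function $u$ is a solution.** Again there is nothing to check on $\Sigma$. For $x\in Q\setminus\Sigma$ we have $F_0(D^2u(x))-g(x)=0$. So it suffices to prove $T_y(x,D^2u(x))\le0$ for every $y\in\Omega$. Let $k$ be the depth of $y$, and let $\epsilon>0$ be a small constant independent of $k$.

Suppose first that $|x-y|\le\epsilon(\ell/\mu)^k$. The distance from $K_{k+2}$ to the complement of $K_{k+1}$ is at least $c_*\ell^k$. So for small $\epsilon$ the segment $[x,y]$ avoids $K_{k+2}$, and $u=u_0+\dots+u_{k+2}$ near it. By (3.4), $|D^2u(x)-D^2u(y)|\le C_*\epsilon$. By (3.9),
$$T_y(x,D^2u(x))\le1-2+C_*\epsilon.$$
Fix $\epsilon$ so that the right side is negative.

Suppose now that $|x-y|>\epsilon(\ell/\mu)^k$. Then (3.10) gives
$$T_y(x,D^2u(x))\le C_*3^k-B\epsilon^\gamma\big(\ell^\gamma\mu^{1-\gamma}\big)^k.$$
By (3.3), this is nonpositive for all $k\ge-1$ once $B$ is large.

### 3.5 Conclusion

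(a) We have shown that $F_1(x,D^2u)=0$ and $F_1(x,D^2v)\ge1$. By Lemma 4(1), the maximum of $v-u=w$ over $\bar Q$ exceeds its maximum over $\partial Q$.

(b) One solution is $u$. Let $F_K^+\ge F_1$ be the truncations of §2.4. They are uniformly elliptic, and continuous in $x$ uniformly in $M$. So comparison holds for them, and there are solutions $U_K$ of $F_K^+=0$ with zero boundary values [IL].

The function $v-\max_{\partial Q}v$ is a subsolution of this problem, so it lies below $U_K$. By the ABP and global Hölder estimates [CC, Chapters 3–4], a subsequence of $U_K$ converges uniformly to a solution $U$ of $F_1=0$ with zero boundary values. It satisfies $U-u\ge w-\max_{\partial Q}w$, which is positive somewhere. Hence $U\ne u$.

(c) Write $f\in\mathcal C$ as $f=e^{\delta U}$. Then
$$\mathcal Gf/f=\delta F_1\big(x,\ D^2U+\delta\,DU\otimes DU\big).$$
The function $v-U$ has negative normal derivative on $\partial Q$, so its maximum is interior. At that point $F_1(x,D^2U)\ge1$. Hence $\rho^*\ge\delta$.

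Similarly, $U-u+\epsilon d$ has an interior maximum for every $\epsilon>0$. At that point $F_1(x,D^2U+\epsilon D^2d)\le0$ and $DU=Du-\epsilon Dd$. Letting $\epsilon\to0$ gives $\rho_*\le\Lambda\delta^2\|Du\|_\infty^2$.

Thus $\rho_*<\rho^*$ for small $\delta$. The operator $F$ satisfies (F1) and (H$_\gamma$), so by Theorem A(a) every number in $[\rho_*,\rho^*]$ is an eigenvalue. ∎
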